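\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title{Heat kernels for a prescribed doubling measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every doubling measure on a complete geodesic space is the symmetrizing measure of a diffusion which satisfies the parabolic Harnack inequality and two-sided heat kernel estimates. The space-time scaling function $F(x,R)$ depends on the center $x$, and this cannot be avoided. We also determine how fast $F$ can grow. The supremum of its possible lower scaling exponents equals the growth exponent of the product of resistance and volume on the nets of the space. No symmetry, self-similarity or Poincar\'e inequality is assumed.
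\end{abstract}

\tableofcontents

\section{Introduction}

To let heat flow through a metric space one needs a measure, which stores the heat, and an energy, which conducts it. In Euclidean space both are at hand, and Aronson \cite{A} obtained Gaussian bounds for the heat kernel. Grigor'yan \cite{G} and Saloff-Coste \cite{SC} on manifolds, and Delmotte \cite{De} on graphs, identified these bounds with the parabolic Harnack inequality and characterized them by volume doubling and the Poincar\'e inequality.

On fractals the time needed to travel the distance $R$ is typically $R^\beta$ with $\beta>2$. Telcs \cite{T} allowed this time to be a function $F(x,R)$ of the starting point as well. For random walks he proved that the Harnack inequality is then equivalent to an estimate of the form
\begin{equation}\label{HK}
\frac{c\exp\Big[-C\big(\frac{F(x,d)}{t}\big)^{\frac1{\gamma-1}}\Big]}{V(x,f(x,t))}
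\le p_t(x,y)\le
\frac{C\exp\Big[-c\big(\frac{F(x,d)}{t}\big)^{\frac1{\beta-1}}\Big]}{V(x,f(x,t))}.
\end{equation}
Here $d=d(x,y)$, $V$ is the volume of balls, $f(x,\cdot)$ is the inverse of $F(x,\cdot)$, and $\gamma\le\beta$ are lower and upper scaling exponents of $F$. The problem of recognizing such estimates for a \emph{given} process is by now well understood. We refer to Barlow and Bass \cite{BB2}, Grigor'yan, Hu and Lau \cite{GHL2}, Barlow and Murugan \cite{BM}, and the proof of the resistance conjecture by Eriksson-Bique \cite{EB}.

These theorems do not say whether there is a process to which they apply. A fractal comes with a metric and a measure, but its energy has to be constructed. This was done for the gasket by Barlow and Perkins \cite{BP}, for many finitely ramified sets (see \cite{Ki1}), and for symmetric carpets by Barlow and Bass \cite{BB1}, Kusuoka and Zhou \cite{KZ}, and Cao and Qiu \cite{CQ1}. Sturm \cite{St} treated spaces with a measure contraction property. The closest general theory is that of Kigami \cite{Ki2}, who constructs an energy under the assumption of conductive homogeneity. This assumption says that upper and lower conductance bounds of the approximating graphs match on all scales. Such a match cannot be taken for granted: there is a carpet-like fractal with no standard self-similar energy \cite{CQ2}.

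The aim of this paper is to solve the existence problem when both the metric and the measure are prescribed. It turns out that (\ref{HK}) is the right level of generality. In this form the estimate can be achieved for every doubling measure, and for no other.

\subsection{Basic definitions}

Throughout, $(X,d)$ is a complete geodesic metric space with more than one point. We write $B(x,R)$ for the open balls. The Borel measure $m$ is assumed to satisfy $0<V(x,R):=m(B(x,R))<\infty$.

\begin{definition}
The volume doubling property $(\mathbf{VD})$ holds if there is a $D_V$ such that
\begin{equation}\label{VD}
V(x,2R)\le D_VV(x,R)\qquad\text{for all }x\in X,\ R>0 .
\end{equation}
\end{definition}

\begin{definition}
Let $\gamma>0$. A function $F:X\times(0,\infty)\to(0,\infty)$ belongs to $W(\gamma)$ if it is continuous and strictly increasing in the second variable, and there are $c,C,\beta>0$ such that
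\begin{equation}\label{W}
c\Big(\frac Rr\Big)^{\gamma}\le\frac{F(x,R)}{F(y,r)}\le C\Big(\frac Rr\Big)^{\beta}
\qquad\text{if }0<r\le R,\ d(x,y)\le R .
\end{equation}
The letter $f$ is reserved for the inverse of $F$ in the second variable.
\end{definition}

This is the regularity condition of \cite{T}, where $\gamma$ is called $\beta'$. The further normalizations made there are tied to the unit step of a random walk and are not imposed here.

\begin{definition}
A \emph{heat kernel} on $(X,d,m)$ is a continuous function $p_t(x,y)\ge0$ on $(0,\infty)\times X\times X$, symmetric in $x$ and $y$, such that
\[
\int p_t(x,y)\,dm(y)=1,\qquad \int p_t(x,z)p_s(z,y)\,dm(z)=p_{t+s}(x,y).
\]
For $\gamma>1$ we say that the space \emph{admits} $\mathbf{HK}(\gamma)$ if there are a heat kernel, an $F\in W(\gamma)$ and constants $c,C>0$, $\beta\ge\gamma$ such that (\ref{HK}) holds for all $x,y\in X$ and $t>0$.
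\end{definition}

An \emph{$r$-net} is a set $Y\subset X$ whose points are at mutual distance at least $r$, and for which the balls $B(y,2r)$, $y\in Y$, cover $X$. We write $y\sim z$ if $0<d(y,z)\le6r$. The measure turns $Y$ into a weighted graph with energy
\[
\cD_Y(g)=\sum_{y\in Y}\sum_{z\sim y}V(y,r)\,(g(y)-g(z))^2 .
\]
The resistance $\rho_Y(x,R)\in(0,\infty]$ of an annulus in this graph is given by
\[
\rho_Y(x,R)^{-1}=\min\{\cD_Y(g):\ g=1\text{ on }Y\cap B(x,R),\ g=0\text{ on }Y\setminus B(x,2R)\}.
\]

\begin{definition}
Condition $\mathbf{RV}(\gamma)$ holds if there is a $c>0$ such that for all $x\in X$, $0<r\le R$ and all $r$-nets $Y$
\begin{equation}\label{RV}
\rho_Y(x,R)\,V(x,R)\ge c\,(R/r)^\gamma .
\end{equation}
We put $d_w=d_w(X,d,m)=\sup\{\gamma: RV(\gamma)\text{ holds}\}$.
\end{definition}

The number $d_w$ is defined by the metric and the measure alone. It is a relative of the critical Besov exponent of \cite{GHL1} and of the conductance exponents of \cite{KZ,Ki2}.

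\subsection{Statement of the results}

\begin{theorem}\label{tmain}
If $(X,d,m)$ satisfies $(VD)$, then $d_w\ge2$ and the following statements hold.
\begin{enumerate}
\item The space admits $HK(\gamma)$ for every $1<\gamma<d_w$. The heat kernel is the transition density of an $m$-symmetric diffusion, which satisfies the parabolic Harnack inequality with the same scaling function $F$.
\item The space does not admit $HK(\gamma)$ for any $\gamma>d_w$.
\end{enumerate}
\end{theorem}

In particular
\[
\sup\{\gamma:\ (X,d,m)\text{ admits }HK(\gamma)\}=d_w(X,d,m).
\]
This is an Einstein relation, ``time equals resistance times volume'', on the level of exponents. It is valid for every doubling measure.

\begin{corollary}\label{cmain}
For $(X,d,m)$ the following statements are equivalent:
\begin{enumerate}
\item $(VD)$ holds,
\item the space admits $HK(\gamma)$ for some $\gamma>1$,
\item the space admits $HK(\gamma)$ for all $1<\gamma<2$.
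\end{enumerate}
\end{corollary}

The corollary would be false if $F$ were required to be independent of $x$, even for measures with $V(x,R)\simeq R^3$ up to the diameter.

\begin{proposition}\label{pcubes}
Let $X=[-1,0]^3\cup[0,1]^3$, with the inner metric and Lebesgue measure. No heat kernel on $X$ satisfies (\ref{HK}) with a scaling function which is independent of $x$.
\end{proposition}

The estimate (\ref{HK}) survives a bi-Lipschitz change of the metric, so the existence statement extends to quasiconvex spaces. It applies, for instance, to the Hausdorff measure on any quasiconvex Ahlfors regular carpet or sponge, whatever its pattern, and to products of such spaces with different walk dimensions.

\begin{remark}
The theorem leaves the endpoint $\gamma=d_w$ open, and we do not optimize the upper exponent $\beta$. The diffusion depends on many choices and is not claimed to be canonical.
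\end{remark}

Let us describe the proof. When one passes from a scale to a larger one, the ratio between the upper and lower conductance bounds may deteriorate. We multiply the conductances by a weight which brings this ratio back to a fixed constant. The main elements are the following:
\begin{enumerate}
\item a decomposition into cells which are joined at places where only two cells meet,
\item a conductor through each such place, whose conductance is a single number and can therefore be tuned exactly,
\item a choice of the terminals of this conductor for which the point-to-point and the set-to-set conductances are comparable, uniformly in the finer structure.
\end{enumerate}
Weights built scale by scale go back to Vol'berg and Konyagin \cite{VK} and are used in the study of the conformal gauge \cite{CP}. Barlow and Murugan \cite{BM} adapt the measure to a given energy in this way, whereas we adapt the energy to a given measure. Voronoi cells with random shifts appear in \cite{MPX}, and the local lemma is used to decompose doubling spaces in \cite{GKL}. Our condition (\ref{TR}) is a form of the cutoff Sobolev inequality of \cite{BB2}.

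Section \ref{sprel} collects the preliminaries. The cells are constructed in Section \ref{scells} and the conductances in Section \ref{sren}. Section \ref{shk} proves the first part of Theorem \ref{tmain}. The remaining statements are proved in Section \ref{sconv}.

\section{Definitions and preliminaries}\label{sprel}

\subsection{The volume}

From now on $(VD)$ is assumed. We write $a\simeq b$ if $a/b$ is bounded above and below by positive constants, and $N_s(S)=\{x:d(x,S)<s\}$. With $\alpha=\log_2D_V$ we have
\[
V(x,R)\le C(R/r)^\alpha V(y,r)\qquad\text{if }r\le R,\ d(x,y)\le R.
\]
Consequently a ball of radius $R\geq r$ contains at most $C(R/r)^\alpha$ points of an $r$-net, and closed balls are compact.

Suppose two points of an $r$-net $Y$ are joined by a curve $\sigma$ of length $l$. Cut $\sigma$ into pieces of length at most $r$ and move the division points to $Y$. This gives a path in $(Y,\sim)$ between the two points, which lies in $N_{2r}(\sigma)$ and has at most $l/r+1$ steps. We say that this path \emph{follows} $\sigma$.

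\subsection{The resistance}

\begin{lemma}\label{ltwo}
$RV(2)$ holds, so $d_w\ge2$.
\end{lemma}

\begin{proof}
Take $g=\min\{1,(2-d(x,\cdot)/R)_+\}$. Its increments along edges are at most $6r/R$, and they vanish at vertices outside $B(x,8R)$. Hence $\cD_Y(g)\le C(r/R)^2V(x,R)$.
\end{proof}

For a function $g$ on an $r$-net put
\[
|\nabla g|(y)=\max\{|g(z)-g(y)|:z\in Y,\ d(y,z)\le8r\}.
\]
Following geodesics, we see that $\sum_yV(y,r)|\nabla g|(y)^2\le C\cD_Y(g)$. We need cutoff functions with small energy and also with small gradient. Since the hypotheses do not change when the metric is multiplied by a constant, we state the lemma for $r=1$.

\begin{lemma}\label{lcut}
Assume $RV(\gamma')$, and fix $\varepsilon\in(0,1)$ and $n\in\mathbb N$. There is an $A$ with the following property. Let $Y$ be a $1$-net, let $s=\varepsilon L/100\ge4n$, and let $\emptyset\ne S\subset B(x,3L)$. Then there is a $g:Y\to[0,1]$ such that $g(y)=1$ if $d(y,S)\le2s$, $g(y)=0$ if $d(y,S)>4s$, and
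\[
|\nabla g|\le\frac2n,\qquad \sum_yV(y,1)|\nabla g|(y)^2\le AL^{-\gamma'}V(x,L).
\]
\end{lemma}

\begin{proof}
Let $S_i=\{d(\cdot,S)\le2s+2is/n\}$. For $0\le i<n$ cover $S_i$ by balls of radius $s/n$ centered in $S_i$. Their number can be bounded in terms of $D_V$, $\varepsilon$ and $n$. Take the minimizers in the definition of $\rho_Y$ for these balls, with values in $[0,1]$, and let $g_i$ be their maximum. Then $g_i=1$ on $S_i$ and $g_i=0$ outside $S_{i+1}$. The energy of a maximum is at most the sum of the energies, so $\cD_Y(g_i)\le A'L^{-\gamma'}V(x,L)$.

Put $g=\frac1n\sum_ig_i$. If $d(y,z)\le8\le2s/n$, then $g_i(y)\ne g_i(z)$ for at most two indices $i$. Both estimates follow.
\end{proof}

\subsection{Dirichlet forms and the Harnack inequality}

Let $\cE$ be a strongly local regular Dirichlet form on $L^2(m)$, with energy measure $\Gamma(g)$ (see \cite{FOT}). Let $F\in W(\gamma)$ for some $\gamma>0$. We consider the following conditions, each required for all centers, radii and times.

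The Poincar\'e inequality $\mathbf{PI}(F)$ states that for $B=B(x,R)$ and all $g$ in the domain
\begin{equation}\label{PI}
\inf_{a\in\mathbb R}\int_B(g-a)^2dm\le CF(x,R)\,\Gamma(g)(B(x,CR)).
\end{equation}
The capacity bound $\mathbf{Cap}(F)$ states that there is a $\varphi$ in the domain, with $0\le\varphi\le1$, $\varphi=1$ on $B(x,R)$ and $\varphi=0$ outside $B(x,2R)$, such that
\begin{equation}\label{Cap}
\cE(\varphi,\varphi)\le CV(x,R)/F(x,R).
\end{equation}
By $\mathbf{UE}(F)$ we mean the upper bound in (\ref{HK}) for some $\beta>1$. The near diagonal lower estimate $\mathbf{NDLE}(F)$ states that for some $\delta_0>0$
\begin{equation}\label{NDLE}
p_t(x,y)\ge\frac{c}{V(x,f(x,t))}\qquad\text{if }d(x,y)\le\delta_0f(x,t).
\end{equation}
Finally, the parabolic Harnack inequality $\mathbf{PH}(F)$ holds if there are $0<c_1<c_2<c_3<c_4$, $\delta_0\in(0,1)$ and $C$ such that, with $T=F(x,R)$, every bounded solution $u\ge0$ of the heat equation in $(0,c_4T)\times B(x,R)$ satisfies
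\begin{equation}\label{PH}
\operatorname*{ess\,sup}_{(c_1T,c_2T)\times B(x,\delta_0R)}u\le C\operatorname*{ess\,inf}_{(c_3T,c_4T)\times B(x,\delta_0R)}u .
\end{equation}

We use the following known theorem.

\begin{theorem}\label{tknown}
Under $(VD)$ the following statements are equivalent:
\begin{enumerate}
\item $PI(F)$ and $Cap(F)$ hold,
\item the semigroup of $\cE$ has a heat kernel which satisfies $UE(F)$ and $NDLE(F)$,
\item $PH(F)$ holds.
\end{enumerate}
In this case there is a $\vartheta>0$ such that for $|t-t'|\le t/2$
\begin{equation}\label{Hol}
|p_t(x,y)-p_{t'}(x,y')|\le\frac{C}{V(x,f(x,t))}\Big(\frac{|t-t'|+F(y,d(y,y'))}{t}\Big)^{\vartheta}.
\end{equation}
The constants in the conclusions depend only on those in the hypotheses.
\end{theorem}

For $F=R^\beta$ this holds without assuming that the metric is geodesic. With a cutoff Sobolev inequality in place of $Cap(F)$ it is contained in \cite{BGK,GHL2}; see \cite[Theorem 4.5]{KM} for a version which includes bounded spaces. The replacement of that inequality by $Cap(F)$ is the theorem of \cite{EB}.

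A general $F$ is reduced to this case as in \cite[Section 5]{BM}. For large $\beta$ there is a metric $d_F$, quasisymmetric to $d$, with $d_F(x,y)^\beta\simeq F(x,d(x,y))$. In this metric the conditions above become the usual ones for $R^\beta$.

\begin{lemma}\label{ldiff}
A heat kernel which satisfies $UE(F)$ is the transition density of a diffusion. Its Dirichlet form is regular and strongly local.
\end{lemma}

\begin{proof}
Summation over dyadic annuli, using $(VD)$ and (\ref{W}), gives
\begin{equation}\label{tail}
\int_{X\setminus B(x,R)}p_t(x,y)\,dm(y)\le C\exp\big[-c(F(x,R)/t)^{1/(\beta-1)}\big].
\end{equation}
By symmetry and $UE(F)$ we have $p_t(x,y)\to0$ as $x\to\infty$, locally uniformly in $y$. So the semigroup is Feller, and its Dirichlet form is regular (cf.\ \cite[Lemma 2.8]{BBKT}). The right side of (\ref{tail}) is $o(t)$ as $t\to0$, locally uniformly in $x$. The paths are therefore continuous by the Dynkin--Kinney criterion. As there is no killing, the form is strongly local \cite[Section 4.5]{FOT}.
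\end{proof}

\begin{lemma}\label{lchain}
If $F\in W(\gamma)$ with $\gamma>1$, then $NDLE(F)$ implies the lower bound in (\ref{HK}).
\end{lemma}

\begin{proof}
We use a chain of balls with varying radii, as in \cite{T}. Let $d=d(x,y)$, and let $q\ge1$ be the least integer with $q^{\gamma-1}\ge MF(x,d)/t$, where $M$ is a large constant. Take equally spaced points $x=z_0,\dots,z_q=y$ on a geodesic, and put $R_i=f(z_i,t/q)$. By (\ref{W}),
\[
F(z_i,d/q)\le Cq^{-\gamma}F(x,d)\le\frac CM\cdot\frac tq .
\]
Given $\eta\in(0,1)$, we can thus choose $M$ so that $d/q\le\eta R_i$ for all $i$. Again by (\ref{W}), $f(z,t/q)\simeq R_i$ for $z\in B(z_i,R_i)$, and in particular $R_{i+1}\simeq R_i$. If $\eta$ is small, (\ref{NDLE}) now gives
\[
p_{t/q}(z,z')\ge c/V(z_i,R_i)\qquad\text{for }z\in B(z_i,\eta R_i),\ z'\in B(z_{i+1},\eta R_{i+1}).
\]
Integrating over the intermediate balls we obtain $p_t(x,y)\ge c^q/V(x,R_0)$. Since $R_0\le f(x,t)$, this is the required bound.
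\end{proof}

\section{Cells and bonds}\label{scells}

Let $Z$ be an $L$-net, and let $a_v\in[0,L/2]$ be given for $v\in Z$. We define the \emph{excess} $b_v$ and the \emph{cell} $X_v$ by
\[
b_v(x)=d(x,v)+a_v-\min_{z\in Z}\big(d(x,z)+a_z\big),\qquad X_v=\{b_v=0\}.
\]
The function $b_v$ is nonnegative and $2$-Lipschitz, and
\begin{equation}\label{near}
d(x,v)<\tfrac52L+b_v(x).
\end{equation}
The cells are closed and cover $X$. We have $v\in X_v$, and $b_z(v)\ge L/2$ for $z\ne v$.

\begin{definition}
Let $\delta=\varepsilon L$. A pair $e=\{u,v\}$ of distinct points of $Z$ is a \emph{bond} if there is a point $x_e\in X_u\cap X_v$ such that $b_z(x_e)\ge\delta$ for all $z\in Z\setminus e$.
\end{definition}

By (\ref{near}), the number of bonds containing a given point is bounded in terms of $D_V$.

\begin{lemma}\label{lcells}
There is an $\varepsilon\in(0,1/10)$, depending only on $D_V$, for which the numbers $a_v$ can be chosen so that any two neighbors $u\sim v$ of $Z$ are joined by a chain of bonds with all vertices in $B(u,9L)$.
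\end{lemma}

\begin{proof}
For each pair $u\sim v$ fix a geodesic $\sigma$ from $u$ to $v$, and a $\delta$-dense set of at most $7/\varepsilon$ points on it. Let the $a_z$ be independent and uniform on $[0,L/2]$. Call the pair \emph{bad} if, at one of the chosen points $x$, three of the numbers $d(x,z)+a_z$, $z\in Z\cap B(u,10L)$, differ pairwise by less than $3\delta$.

This event has probability at most $C\varepsilon^{-1}\varepsilon^2$. It depends only on the shifts in $B(u,10L)$, so it shares variables with at most $C$ other such events. If $\varepsilon$ is small, the Lov\'asz local lemma \cite{EL} shows that any finite family of these events can be avoided. Their complements are closed in the compact space $[0,L/2]^Z$, so all of them can be avoided.

For such shifts, at each point of $\sigma$ at most two excesses are smaller than $\delta$. Hence two cells which meet on $\sigma$ form a bond. The connected set $\sigma$ is covered by finitely many closed cells, so there is a chain of such cells from $X_u$ to $X_v$. Their centers lie in $B(u,9L)$ by (\ref{near}).
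\end{proof}

Fix these shifts and put $s=\delta/100$. For a bond $e=\{u,v\}$ choose geodesics $\sigma_e^u$ and $\sigma_e^v$ from $u$ and $v$ to $x_e$, and let $\sigma_e$ be their union. We define the two \emph{ends} and the \emph{middle} of $\sigma_e$ by
\begin{gather*}
\tau_e^u=\{x\in\sigma_e^u:b_v(x)\ge\delta/4\},\qquad
\tau_e^v=\{x\in\sigma_e^v:b_u(x)\ge\delta/4\},\\
M_e=\{x\in\sigma_e:b_u(x)\le\delta/4,\ b_v(x)\le\delta/4\}.
\end{gather*}

\begin{lemma}\label{lsep}
We have $\sigma_e=\tau_e^u\cup M_e\cup\tau_e^v$. The set $\tau_e^u$ is a geodesic segment in $X_u$ which starts at $u$. Furthermore,
\begin{align*}
d(\sigma_e,X_z)&\ge50s&&\text{for }z\notin e,\\
d(\tau_e^u,X_z)&\ge12s&&\text{for }z\ne u,\\
d(M_e,\sigma_{e'})&\ge37s&&\text{for bonds }e'\ne e.
\end{align*}
\end{lemma}

\begin{proof}
Move from $x_e$ to $u$ along $\sigma_e^u$. The distance to $u$ decreases at unit speed, and no other distance decreases faster. So $b_u$ stays equal to $0$ and all other excesses are nondecreasing. This proves the first two assertions and shows that $b_z\ge\delta$ on $\sigma_e$ for $z\notin e$.

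The first two inequalities now follow from the Lipschitz bound on $b_z$. For the third, take $z\in e\setminus e'$. Then $b_z\le\delta/4$ on $M_e$, while $b_z\ge\delta$ on $\sigma_{e'}$.
\end{proof}

\section{Renormalization of the conductances}\label{sren}

Fix $1<\gamma<\gamma'$ such that $RV(\gamma')$ holds. In this section $C,C_0,C_1$ denote constants which depend \emph{only on} $D_V$. We shall choose five further constants, in the order
\[
n,\ \Theta,\ L,\ K,\ H .
\]
In particular, ``$L$ is large'' allows dependence on $n$, $\Theta$, $\gamma$, $\gamma'$ and the constants in $(VD)$ and $RV(\gamma')$, but not on $K$ or $H$.

\subsection{Networks}

Let $r_k=L^{-k}$ for $k\in\mathbb Z$, and choose $r_k$-nets $Y_k$ with $Y_k\subset Y_{k+1}$. For $k\ge0$ one can take increasing maximal $r_k$-separated sets. For $k<0$ one takes a maximal $r_k$-separated subset of $Y_{k+1}$.

Fix $N\geq 0$ so large that $Y_N$ has more than one point. Let $\cG=\cG_N$ be the graph $(Y_N,\sim)$ with each edge replaced by a copy of $[0,1]$. Let $\iota:\cG\to X$ map each edge at constant speed onto a geodesic between its endpoints. Subsets of $X$ and functions on $X$ are transferred to $\cG$ by $\iota$ without change of notation.

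Let $\cF$ be the space of continuous functions on $\cG$ which belong to $H^1$ on each edge. A \emph{conductance} is a measurable function $\mathsf c$ on $\cG$ which is bounded away from $0$ and $\infty$ on each edge. It defines the energy measure
\[
d\Gamma(g)=\mathsf c(\xi)\,g'(\xi)^2\,d\xi,\qquad g\in\cF .
\]

\begin{definition}
A conductance is \emph{good at level $k\le N$} if there are functions $\psi_v\in\cF$, $v\in Y_k$, with
\[
0\le\psi_v\le1,\qquad \psi_v=0\text{ outside }B(v,4r_k),\qquad\sum_v\psi_v\ge1,
\]
such that for all $v\in Y_k$, all neighbors $u\sim v$ in $Y_k$ and all $g\in\cF$
\begin{align}
\Gamma(\psi_v)(\cG)&\le\Theta\,V(v,r_k),\label{CE}\\
V(v,r_k)\,(g(u)-g(v))^2&\le\Theta\,\Gamma(g)(B(v,20r_k)),\label{RU}\\
\int(g-g(v))^2\,d\Gamma(\psi_v)&\le K\,\Gamma(g)(B(v,20r_k)).\label{TR}
\end{align}
\end{definition}

Let $\mathsf c_N$ be equal to $V(y,r_N)+V(z,r_N)$ on the edge $yz$. On each edge starting at $v$, let $\psi_v$ be $1$ on $[0,\frac12]$, $0$ on $[\frac35,1]$, and linear in between. Let $\psi_v=0$ on the other edges. By the Cauchy--Schwarz inequality on single edges, $\mathsf c_N$ is good at level $N$ as soon as $\Theta,K\ge C$.

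The next proposition is the core of the paper. Its point is that $\Theta$ and $K$ are reproduced without loss.

\begin{proposition}\label{pstep}
The constants $\Theta,L,K,H$ can be chosen, independently of $k$ and $N$, so that the following holds. If $\mathsf c$ is good at level $k+1$, then there is a function $w:X\to[1,H]$ such that $L^\gamma w\,\mathsf c$ is good at level $k$, and $\log w$ is Lipschitz with constant $(\log H)/r_{k+1}$.
\end{proposition}

The proof takes up the rest of the section. We rescale the metric so that $r_{k+1}=1$ and $r_k=L$, and write $Y=Y_{k+1}$, $Z=Y_k$. The symbols $\Gamma$ and $\psi_y$, $y\in Y$, refer to the given conductance $\mathsf c$. We use the cells and bonds of $Z$ constructed in Section \ref{scells}.

\subsection{Estimates on the finer scale}

Put $a=\alpha+3$. Suppose $y,y'\in Y$ are joined by a curve $\sigma$ of length at most $5L$. Apply (\ref{RU}) along a path which follows $\sigma$. Each vertex $z$ of this path has $V(z,1)\ge C^{-1}L^{-\alpha}V(y,L)$, so for large $L$
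\begin{equation}\label{crude}
(g(y)-g(y'))^2\le\frac{L^a}{V(y,L)}\,\Gamma(g)(N_{22}(\sigma)).
\end{equation}

A function $g$ on $Y$ is turned into a function on $\cG$ by
\[
Ig=\sum_yg(y)\psi_y\Big/\sum_y\psi_y .
\]
At each point $Ig$ is an average of values of $g$ within distance $4$, and
$(Ig)'=\sum_y(g(y)-Ig)\psi_y'\big/\sum_y\psi_y$. Hence
\begin{equation}\label{interp}
\Gamma(Ig)\le C\sum_y|\nabla g|(y)^2\,\Gamma(\psi_y).
\end{equation}

Apply $I$ to the functions given by Lemma \ref{lcut} for $S=X_u$ and for $S=M_e$. Call the results $\lambda_u$ and $\chi_e$. They take values in $[0,1]$, equal $1$ on $N_s(S)$, and vanish outside $N_{5s}(S)$.

Let $\phi$ be $\lambda_u$ or one of the $\chi_e$ with $u\in e$. By (\ref{interp}), (\ref{CE}) and $\gamma<\gamma'$, for large $L$
\begin{gather}
\Gamma(\phi)\le\frac{C}{n^2}\sum_{y\in Y\cap B(u,3L)}\Gamma(\psi_y),\label{flat}\\
\Gamma(\phi)(\cG)\le C\Theta AL^{-\gamma'}V(u,L)\le L^{-\gamma}\inf_{x\in B(u,3L)}V(x,L).\label{small}
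\end{gather}

\subsection{The weight}

Let $\ell=\sqrt L$ and $J=\lceil L^{1/4}\rceil$. We take $L$ so large that
\begin{equation}\label{large}
3(J+1)\ell\le s/2,\qquad 2^J>L^a,\qquad \ell\ge40\,a\log L .
\end{equation}
Let $\theta:\mathbb R\to[0,1]$ be $1$ on $(-\infty,\ell]$, $0$ on $[2\ell,\infty)$, and linear in between.

Fix a bond $e=\{u,v\}$. The conductance which we want it to have is
\[
\kappa_e=L^{-\gamma}V(x_e,L).
\]
Let $\cG_e$ be the finite union of those edges which meet $B(x_e,3L)$. It contains $N_{5s}(\sigma_e)$ and is contained in $B(x_e,4L)$. For $t\ge1$ and $1\le j\le J+1$ define a weight and two terminals by
\[
\omega_t(x)=t^{\theta(d(x,\sigma_e))},\qquad T_j^z=\{x:d(x,\tau_e^z)\le3j\ell\}\quad(z=u,v).
\]
The conductance between the terminals is
\[
\mathcal C_j(t)=\min\Big\{\int_{\cG_e}\omega_t\,d\Gamma(h):\ h=1\text{ on }T_j^u,\ h=0\text{ on }T_j^v\Big\}.
\]
By weak compactness in $H^1(\cG_e)$ the minimum is attained by a function with values in $[0,1]$. The quantity $\mathcal C_j(t)$ is nondecreasing in $j$. It is continuous in $t$, because
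\begin{equation}\label{homog}
\mathcal C_j(t)\le\mathcal C_j(t')\le(t'/t)\,\mathcal C_j(t)\qquad\text{for }t\le t'.
\end{equation}

\begin{lemma}\label{ltune}
There are $j\le J$ and $t\in[1,L^a]$ such that
\[
\mathcal C_j(t)=\kappa_e,\qquad\mathcal C_{j+1}(t)\le2\kappa_e .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lsep} the function $\lambda_u$ is admissible for every $j$. So (\ref{small}) gives $\mathcal C_j(1)\le\kappa_e$. On the other hand, $\omega_t=t$ on $N_{22}(\sigma_e)$, and (\ref{crude}) gives $\mathcal C_j(L^a)\ge V(u,L)\ge\kappa_e$.

Let $t_j$ be the least $t\geq 1$ with $\mathcal C_j(t)=\kappa_e$. Then $L^a\ge t_1\ge\dots\ge t_{J+1}\ge1$. Since $2^J>L^a$, there is a $j\le J$ with $t_j\le2t_{j+1}$. Take $t=t_j$ and use (\ref{homog}).
\end{proof}

Fix such $j$ and $t$, which depend on $e$, and write $\omega_e=\omega_t$. For $H\ge L^a$ define
\[
w_e(x)=\max\Big\{\omega_e(x),\ H^{\theta(d(x,\tau_e^u\cup\tau_e^v)-3j\ell)}\Big\},\qquad w=\max_ew_e ,
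\]
with $w=1$ if there are no bonds. Then $1\le w\le H$, and $\log w$ is Lipschitz with constant $(\log H)/\ell$. We record three properties of $w_e$:
\begin{align}
w_e&=H&&\text{on }\Omega^z:=N_{(3j+1)\ell}(\tau_e^z),\quad z=u,v,\label{w1}\\
w_e&=\omega_e&&\text{outside }T_{j+1}^u\cup T_{j+1}^v,\label{w2}\\
w_e&=1&&\text{outside }N_s(M_e)\cup T_{j+1}^u\cup T_{j+1}^v.\label{w3}
\end{align}
Thus the very good conductor surrounds the smaller terminals and lies inside the larger ones. The smaller terminals will give the lower conductance bound, and the larger ones the upper bound.

\subsection{The cutoff functions}

Let $h_e^u$ be a minimizer for $\mathcal C_{j+1}(t)$ with values in $[0,1]$, and let $h_e^v=1-h_e^u$. For $u\in Z$ set
\[
\Psi_u=\lambda_u+\sum_{e\ni u}\chi_e\,(h_e^u-\lambda_u).
\]
By Lemma \ref{lsep} the sets $N_{5s}(M_e)$ are disjoint. Hence $0\le\Psi_u\le1$. By (\ref{near}), $\Psi_u$ vanishes outside $B(u,4L)$.

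We also have $\sum_u\Psi_u\ge1$. Where all $\chi_e$ vanish this holds because the cells cover $X$. For $e=\{u,v\}$ the set $N_{5s}(M_e)$ lies in $X_u\cup X_v$, and there
\[
\Psi_u+\Psi_v=\chi_e+(1-\chi_e)(\lambda_u+\lambda_v)\ge1 .
\]

\begin{lemma}\label{ldom}
As measures on $\cG$,
\begin{equation}\label{dom}
w\,\Gamma(\Psi_u)\le3\Gamma(\lambda_u)+3\sum_{e\ni u}\Big(\Gamma(\chi_e)+\mathbf 1_{\cG_e}\,\omega_e\,\Gamma(h_e^u)\Big).
\end{equation}
\end{lemma}

\begin{proof}
On $\{w=1\}$ this is the Leibniz rule. Consider the set where $w=w_e>1$ for a given bond $e$. By (\ref{w3}) it is covered by the two terminals $T_{j+1}^z$, $z\in e$, and by $N_s(M_e)$. On all these sets $\chi_{e'}=0$ for $e'\ne e$, by Lemma \ref{lsep}.

On $T_{j+1}^z$ the function $\lambda_u$ equals $1$ if $z=u$, and $0$ otherwise. If $u\in e$, then $h_e^u$ has the same value there. So $\Psi_u$ is constant on $T_{j+1}^z$, and its derivative vanishes almost everywhere on this set.

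On $N_s(M_e)$ we have $\Psi_u=0$ if $u\notin e$, and $\Psi_u=h_e^u$ if $u\in e$. Outside the terminals $w_e=\omega_e$ by (\ref{w2}). This proves (\ref{dom}).
\end{proof}

The right side of (\ref{dom}) does not depend on $H$. Together with (\ref{small}) and Lemma \ref{ltune} it gives
\begin{equation}\label{newCE}
\int w\,d\Gamma(\Psi_u)\le C_0L^{-\gamma}V(u,L).
\end{equation}

\begin{lemma}\label{ltrace}
For large $L$ and all $g\in\cF$,
\[
\int(g-g(u))^2\,w\,d\Gamma(\Psi_u)\le C_1\Big(\frac K{n^2}+L^{2a+1}\Big)\int_{B(u,20L)}w\,d\Gamma(g).
\]
\end{lemma}

\begin{proof}
We may assume $g(u)=0$. Denote the integral on the right by $E$. Let $\omega$ be the constant $1$ or one of the $\omega_e$. Then $1\le\omega\le\min\{w,L^a\}$. By (\ref{large}), $\omega$ varies by a factor of at most $3$ on any ball of radius $20$.

For $y\in Y\cap B(u,3L)$ use $g^2\le2(g-g(y))^2+2g(y)^2$. Apply (\ref{TR}) to the first term, and (\ref{CE}) and (\ref{crude}) to the second. This gives
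\[
\int g^2\omega\,d\Gamma(\psi_y)\le CK\int_{B(y,20)}\omega\,d\Gamma(g)+2L^{2a}\Theta\frac{V(y,1)}{V(u,L)}E .
\]
Sum over $y$ and use (\ref{flat}). For $\phi=\lambda_u$, and for $\phi=\chi_e$ with $u\in e$, we get
\begin{equation}\label{trphi}
\int g^2\omega\,d\Gamma(\phi)\le C\Big(\frac K{n^2}+L^{2a+1}\Big)E ,
\end{equation}
provided $L\ge\Theta$.

It remains to treat $h=h_e^u$. The function $g^2(h-\lambda_u)$ vanishes on both terminals $T_{j+1}^z$, so it is an admissible variation of the minimizer $h$. Writing $d\nu=\omega_e\mathsf c\,d\xi$ on $\cG_e$, we obtain
\[
\int g^2h'^2\,d\nu=\int g^2h'\lambda_u'\,d\nu-2\int g\,(h-\lambda_u)\,g'h'\,d\nu .
\]
Since $|h-\lambda_u|\le1$, the Cauchy--Schwarz inequality yields
\[
\int_{\cG_e}g^2\omega_e\,d\Gamma(h)\le2\int g^2\omega_e\,d\Gamma(\lambda_u)+8E .
\]
Now (\ref{trphi}) and (\ref{dom}) complete the proof.
\end{proof}

\subsection{The resistance between neighbors}

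\begin{lemma}\label{lres}
If $H$ is large enough, depending on $D_V$, $\Theta$, $L$ and $K$, then for every bond $e=\{u,v\}$ and every $g\in\cF$
\[
\kappa_e\,(g(u)-g(v))^2\le4\int_{\cG_e}w\,d\Gamma(g).
\]
\end{lemma}

\begin{proof}
We may assume $g(u)=1$ and $g(v)=0$. Denote the integral by $E$. For $z=u,v$ let $\zeta_z$ be $I$ applied to the indicator function of $\{y\in Y:d(y,\tau_e^z)\le3j\ell+4\}$. Then $\zeta_z=1$ on $T_j^z$, and $\zeta_u,\zeta_v$ have disjoint supports. By (\ref{interp}),
\[
\Gamma(\zeta_z)\le C\sum_{y\in S_z}\Gamma(\psi_y),\qquad S_z=\{y\in Y:d(y,\tau_e^z)\le3j\ell+12\}.
\]
Join $z$ to a point $y\in S_z$ by going along $\tau_e^z$ to a point nearest to $y$, and then along a geodesic. As $\ell\ge40$, the $22$-neighborhood of this curve lies in $\Omega^z$. So (\ref{TR}), (\ref{CE}), (\ref{crude}) and then (\ref{w1}) give
\begin{equation}\label{blend}
\int(g-g(z))^2\,d\Gamma(\zeta_z)\le A_1\,\Gamma(g)(\Omega^z)\le\frac{A_1}{H}E,
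\end{equation}
where $A_1$ depends only on $D_V,\Theta,L,K$.

The function $\tilde g=g+\zeta_u(1-g)-\zeta_vg$ equals $1$ on $T_j^u$ and $0$ on $T_j^v$. Its derivative is
\[
\tilde g'=(1-\zeta_u-\zeta_v)g'+(1-g)\zeta_u'-g\zeta_v' .
\]
We use $\tilde g$ as a competitor for $\mathcal C_j(t)$. In that problem the energy is weighted by $\omega_e\le\min\{w,L^a\}$, and $H$ does not occur. By Lemma \ref{ltune} and (\ref{blend}),
\[
\kappa_e\le\int_{\cG_e}\omega_e\,d\Gamma(\tilde g)\le3E+\frac{6L^aA_1}{H}E\le4E
\]
if $H\ge6L^aA_1$.
\end{proof}

By Lemma \ref{lcells}, neighbors $u\sim v$ in $Z$ are joined by a chain of at most $C$ bonds $e$. For each of them $\cG_e\subset B(u,20L)$ and $\kappa_e\ge C^{-1}L^{-\gamma}V(u,L)$. After enlarging $C_0$ we conclude that
\begin{equation}\label{newRU}
L^{-\gamma}V(u,L)\,(g(u)-g(v))^2\le C_0\int_{B(u,20L)}w\,d\Gamma(g).
\end{equation}

\begin{proof}[Proof of Proposition \ref{pstep}]
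Recall that $C_0$ and $C_1$ depend only on $D_V$. Choose $n$ with $n^2\ge2C_1$, and $\Theta\ge C_0$. Next take $L$ as large as was required above. Then take $K\ge2C_1L^{2a+1}$. Finally take $H\ge L^a$ as in Lemma \ref{lres}. We also take $\Theta$ and $K$ large enough for $\mathsf c_N$ to be good at level $N$.

The energy measure of $L^\gamma w\,\mathsf c$ is $L^\gamma w\,\Gamma$. For the functions $\Psi_u$, conditions (\ref{CE}), (\ref{RU}) and (\ref{TR}) at level $k$ follow from (\ref{newCE}), (\ref{newRU}) and Lemma \ref{ltrace}, respectively.
\end{proof}

\section{The heat kernel}\label{shk}

In this section constants may depend on all the choices made so far, but not on $N$.

\subsection{The scaling function}

Start from $\mathsf c_N$ and apply Proposition \ref{pstep} repeatedly. For all $k<N$ we obtain weights $w_k$ and conductances $\mathsf c_k=L^\gamma w_k\mathsf c_{k+1}$, with $\mathsf c_k$ good at level $k$. Fix $o\in X$ and define functions $F_k$, $k\le N$, on $X$ by
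\[
F_0=\prod_{i<0}\frac{w_i(o)}{w_i},\qquad F_k=L^\gamma w_kF_{k+1}.
\]
The Lipschitz constants of the functions $\log w_i$, $i<k$, have sum at most $C/r_k$. So the product converges locally uniformly, and
\begin{equation}\label{Fk}
F_0(o)=1,\qquad L^\gamma\le\frac{F_k}{F_{k+1}}\le L^\gamma H,\qquad
\Big|\log\frac{F_k(x)}{F_k(y)}\Big|\le C\,\frac{d(x,y)}{r_k}.
\end{equation}

The conductance
\[
\mathsf c=\mathsf c_k/F_k
\]
does not depend on $k$. From now on $\Gamma$ denotes its energy measure. By (\ref{Fk}), $F_k$ is comparable to a constant on balls of radius $20r_k$. Hence, simultaneously for all $k\le N$, $v\in Y_k$ and $u\sim v$ in $Y_k$,
\begin{align}
\Gamma(\psi_v)(\cG)&\le C\,\frac{V(v,r_k)}{F_k(v)},\label{finCE}\\
(g(u)-g(v))^2&\le C\,\frac{F_k(v)}{V(v,r_k)}\,\Gamma(g)(B(v,20r_k)),\label{finRU}
\end{align}
where $\psi_v$ are the functions belonging to level $k$.

Put $F^N(x,r_k)=F_k(x)$ for $k\le N$, and interpolate $\log F^N$ linearly in $\log r$. For $r\le r_N$ put $F^N(x,r)=(r/r_N)^2F_N(x)$. By (\ref{Fk}), $F^N\in W(\min\{\gamma,2\})$ uniformly in $N$.

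\subsection{The Harnack inequality on the networks}

Give each edge of $\cG_N$ the length $r_N$, and let $d_N$ be the resulting geodesic metric. Following geodesics of $X$, we find that
\begin{equation}\label{metric}
\tfrac16\,d(\iota\xi,\iota\eta)\le d_N(\xi,\eta)\le d(\iota\xi,\iota\eta)+8r_N .
\end{equation}
Partition $X$ into Borel sets $Q_y$, $y\in Y_N$, with $B(y,r_N/2)\subset Q_y\subset B(y,2r_N)$. Let $m_N$ be the measure on $\cG_N$ which spreads the mass $m(Q_y)$ uniformly over the half edges at $y$. The $m_N$-measure of the $d_N$-ball of radius $R$ about $\xi$ is comparable to $V(\iota\xi,R)$ if $R\ge r_N$, and to $(R/r_N)V(\iota\xi,r_N)$ if $R\le r_N$. So $m_N$ is doubling, uniformly in $N$.

Consider the form $g\mapsto\Gamma(g)(\cG_N)$ on the compactly supported functions in $\cF$. Its closure is a strongly local regular Dirichlet form on $L^2(m_N)$.

\begin{lemma}\label{lnet}
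This form satisfies $PI(F^N)$ and $Cap(F^N)$ on $(\cG_N,d_N,m_N)$, with constants independent of $N$.
\end{lemma}

\begin{proof}
Let $B$ be the $d_N$-ball of radius $R$ about $\xi_0$, and let $x_0=\iota\xi_0$.

Suppose first that $R\le20r_N$. Then only a bounded number of edges is involved. On them the density of $m_N$ is comparable to $V(x_0,r_N)$, and $\mathsf c\simeq V(x_0,r_N)/F_N(x_0)$. The Cauchy--Schwarz inequality along paths to $\xi_0$ gives (\ref{PI}). A piecewise linear function of $d_N(\xi_0,\cdot)$ gives (\ref{Cap}).

Now let $R>20r_N$, and choose $k\le N$ with $20r_k<R\le20r_{k-1}$. By (\ref{metric}), the support of each $\psi_v$ of level $k$ has $d_N$-diameter at most $16r_k$. Let $\varphi=\min\{1,\sum\psi_v\}$, where the sum is over those $\psi_v$ whose support meets $B$. There are at most $C$ of them, so (\ref{finCE}) gives (\ref{Cap}).

For the Poincar\'e inequality let $\xi\in B$ and $x=\iota\xi$. For $k\le i<N$ let $y_i(\xi)$ be a point of $Y_i$ nearest to $x$. Let $y_N(\xi)$ be a vertex nearest to $\xi$, and let $y_{N+1}(\xi)=\xi$. For $i<N$, the points $y_i$ and $y_{i+1}$ are joined by a path of at most $C$ steps in $Y_{i+1}$. By (\ref{finRU}) and (\ref{Fk}),
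\[
(g(y_i)-g(y_{i+1}))^2\le CL^{-\gamma(i-k)}F_k(x_0)\,\frac{\Gamma(g)(B(x,Cr_i))}{V(x,r_i)} .
\]
For $i=N$ the same bound follows from the Cauchy--Schwarz inequality on one edge. By Fubini's theorem and $(VD)$,
\[
\int_B\frac{\Gamma(g)(B(\iota\xi,Cr_i))}{V(\iota\xi,r_i)}\,dm_N(\xi)\le C\,\Gamma(g)(B(x_0,CR)).
\]
Summing a geometric series of $L^2$ norms, we get
\[
\int_B\big(g(\xi)-g(y_k(\xi))\big)^2dm_N(\xi)\le CF_k(x_0)\,\Gamma(g)(B(x_0,CR)).
\]
Finally $y_k(\xi)$ is joined to $y_k(\xi_0)$ by at most $C$ steps in $Y_k$. By (\ref{finRU}) we may therefore replace $g(y_k(\xi))$ by the constant $g(y_k(\xi_0))$. In view of (\ref{metric}), this is (\ref{PI}).
\end{proof}

By Theorem \ref{tknown}, $\cG_N$ has a heat kernel $p^N$ which satisfies $UE(F^N)$, $NDLE(F^N)$ and (\ref{Hol}), with constants independent of $N$.

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{tmain}, part 1]
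Lemma \ref{ltwo} shows that $d_w\ge2$. Given $1<\gamma<d_w$, choose $\gamma'>\gamma$ for which $RV(\gamma')$ holds, and carry out the construction for every large $N$.

The functions $F_k$ depend on $N$, but the bounds (\ref{Fk}) do not. By the Arzel\`a--Ascoli theorem there is a subsequence along which every $F_k$ converges locally uniformly. The limits satisfy (\ref{Fk}) for all $k\in\mathbb Z$. Hence $F^N$ converges locally uniformly to a function $F\in W(\gamma)$, and the inverse functions converge as well.

Define $q^N_t(x,x')=p^N_t(y,y')$ for $x\in Q_y$ and $x'\in Q_{y'}$. By $UE(F^N)$ these functions are uniformly bounded on compact subsets of $(0,\infty)\times X\times X$. By (\ref{Hol}) and (\ref{metric}) they are equicontinuous there, up to an error which tends to $0$ as $N\to\infty$. So a further subsequence converges locally uniformly to a continuous symmetric function $p_t(x,x')$. It inherits $UE(F)$ and $NDLE(F)$, since distances and volumes on $\cG_N$ and $X$ are comparable above the scale $r_N$.

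The identities $\int p_t^N\,dm_N=1$ and $\int p^N_tp^N_s\,dm_N=p^N_{t+s}$ pass to the limit. Indeed, $\iota_*m_N\to m$ vaguely, the integrands converge uniformly on bounded sets, and the tails are uniformly small by (\ref{tail}) applied on $\cG_N$. Thus $p$ is a heat kernel on $(X,d,m)$.

Lemma \ref{lchain} supplies the lower bound in (\ref{HK}). By Lemma \ref{ldiff}, $p$ is the transition density of a diffusion. By Theorem \ref{tknown}, this diffusion satisfies $PH(F)$.
\end{proof}

\section{Restrictions on the scaling function}\label{sconv}

\begin{proof}[Proof of Theorem \ref{tmain}, part 2]
We show that $HK(\gamma)$ implies $RV(\gamma)$. By Lemma \ref{ldiff} and Theorem \ref{tknown}, the Dirichlet form of the heat kernel satisfies $PI(F)$ and $Cap(F)$.

Let $Y$ be an $r$-net and $R\ge r$. We may assume $B(x,2R)\ne X$, since otherwise $\rho_Y(x,R)=\infty$. If $R\le100r$, the indicator function of $B(x,R)$ gives (\ref{RV}). So let $R>100r$. Cover $B(x,\frac54R)$ by a bounded number of balls of radius $R/4$ centered in it, and let $\varphi$ be the maximum of their cutoff functions. Then $\varphi=1$ on $B(x,\frac54R)$, $\varphi=0$ outside $B(x,\frac74R)$, and $\cE(\varphi,\varphi)\le CV(x,R)/F(x,R)$.

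Let $g(y)$ be the mean of $\varphi$ over $B(y,r)$. This function is admissible for $\rho_Y(x,R)$. For $y\sim z$, $PI(F)$ on $B(y,7r)$ gives
\[
V(y,r)(g(y)-g(z))^2\le CF(y,r)\,\Gamma(\varphi)(B(y,Cr)).
\]
Only points $y\in B(x,2R)$ contribute, and for them $F(y,r)\le C(r/R)^\gamma F(x,R)$. The balls $B(y,Cr)$ have bounded overlap. Hence
\[
\cD_Y(g)\le C(r/R)^\gamma F(x,R)\,\cE(\varphi,\varphi)\le C(r/R)^\gamma V(x,R).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cmain}]
The implication $1\Rightarrow3$ is contained in Theorem \ref{tmain}, and $3\Rightarrow2$ is trivial. For $2\Rightarrow1$ take $t=F(x,R)$ and integrate the lower bound in (\ref{HK}) over $B(x,2R)$. This gives $1\ge cV(x,2R)/V(x,R)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pcubes}]
Suppose that (\ref{HK}) holds with $F(x,R)=F(R)$. As before, $PI(F)$ and $Cap(F)$ follow. Let $10r\le R\le1$, and let $\varphi$ be the cutoff function of $B(0,r)$. Define $g=1-\varphi$ on one cube and $g=\varphi-1$ on the other. The two pieces have disjoint compact supports. By regularity and strong locality, $g$ is in the domain and
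\[
\cE(g,g)=\cE(\varphi,\varphi)\le Cr^3/F(r).
\]
The Poincar\'e inequality on $B(0,R)$ now gives $F(R)/F(r)\ge c(R/r)^3$. The proof of part 2 of Theorem \ref{tmain} used only radii bounded by a multiple of the diameter, so $RV(3)$ holds.

On the other hand, take $Y=X\cap r\mathbb Z^3$, where $1/r$ is a large integer. Let $x$ be the center of one cube and $R=1/8$. The annulus is crossed by $cr^{-2}$ disjoint lattice segments. Each has at most $1/r$ edges, and each edge has conductance at least $cr^3$. Hence $\rho_Y(x,R)\le Cr^{-2}$, which contradicts $RV(3)$.
\end{proof}

\bigskip
\noindent\textbf{List of the main conditions}

\begin{center}
\begin{tabular}{lll}
shortcut & equation & name\\[2pt]
$(VD)$ & (\ref{VD}) & volume doubling\\
$W(\gamma)$ & (\ref{W}) & scaling functions with lower exponent $\gamma$\\
$HK(\gamma)$ & (\ref{HK}) & two-sided heat kernel estimate\\
$RV(\gamma)$ & (\ref{RV}) & growth of resistance times volume on nets\\
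$PI(F)$ & (\ref{PI}) & Poincar\'e inequality\\
$Cap(F)$ & (\ref{Cap}) & capacity upper bound\\
$UE(F)$ & (\ref{HK}) & upper estimate\\
$NDLE(F)$ & (\ref{NDLE}) & near diagonal lower estimate\\
$PH(F)$ & (\ref{PH}) & parabolic Harnack inequality
\end{tabular}
\end{center}

\end{document}
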